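# Whitham's equations beyond shocks: global BV stability of periodic waves, and vanishing viscosity for general viscosity matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a diffusively stable periodic wave of a parabolic system, with distinct group velocities different from its phase velocity, is globally stable under all modulations of small total variation. The wavenumber and the means may have different limits at ±∞. If the characteristic fields are genuinely nonlinear or linearly degenerate, the small-wavelength limit is the entropy solution of Whitham's system for all time, and every solution converges at large times to the self-similar Riemann solution. Applied to constant states, the same proof gives the Bianchini–Bressan estimates for general strictly stable viscosity matrices and for the barotropic Navier–Stokes equations.

## 1. Introduction

### 1.1. Previous results

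Johnson, Noble, Rodrigues and Zumbrun [JNRZ] proved that diffusively stable periodic waves of viscous conservation laws are nonlinearly stable, with large-time behaviour given by the second-order Whitham system. Their phase perturbations are bounded, so the wave is the same at both ends. They left open the small-wavelength limit and the case of Riemann data.

To my knowledge, the best results on these problems are as follows.

- **Bounded phase.** For reaction–diffusion systems, large bounded phase modulations are treated in [IS, AdR]. The second paper lists wavenumber offsets as open even in that case, where Whitham's equation is scalar.
- **Different end wavenumbers.** These are treated for the real Ginzburg–Landau equation [BK, GM], and for perturbations of a single spectrally stable defect [SS, BNSZ].
- **Small wavelength.** Whitham's equations are justified while their solution remains smooth [DSSS, NR, HdRS].

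For constant states, Bianchini and Bressan [BB] proved uniform BV and $L^1$ estimates for the identity viscosity matrix, and posed the general case as an open problem. Haspot and Jana [HJ] obtained BV estimates when the viscosity commutes with the flux Jacobian. For barotropic Navier–Stokes, Chen, Kang and Vasseur [CKV] proved the inviscid limit without uniform BV estimates; see [MV] for a recent account.

### 1.2. New results

Consider
$$u_t+q(u)_x=g(u),\qquad q(u)=f(u,u_x,\dots,\partial_x^{2r-2}u)+(-1)^rB(u)\partial_x^{2r-1}u. \tag{1.1}$$
Here $f,g,B$ are smooth and the eigenvalues of $B$ have positive real part. The first $m\ge0$ components of $g$ vanish; a superscript $c$ denotes these conserved components. This class contains viscous conservation laws, reaction–diffusion systems and the KdV/Kuramoto–Sivashinsky equation.

Let $\bar u$ be a nonconstant periodic travelling wave. We work in its frame and scale its period to $1$. Let $L_\xi$, $|\xi|\le\pi$, be the Bloch operators of the linearization, and put $N=m+1$. We assume:

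- **(D)** $\operatorname{Re}\operatorname{spec}L_\xi\le-c_0\xi^2$ for some $c_0>0$. The only eigenvalue of $L_0$ on the imaginary axis is $0$, with algebraic multiplicity $N$.
- **(H)** The small eigenvalues are $\lambda_j(\xi)=-ia_j\xi+o(\xi)$, with distinct $a_j$.
- **(N)** No $a_j$ vanishes.

Conditions (D) and (H) are those of [JNRZ]. Condition (N) says that no group velocity equals the phase velocity.

After a translation, fix a vector $\ell$ with $\ell\cdot\bar u'(0)=1$. As shown in §6, the nearby waves $\phi^w(x-c(w)t)$ are parametrized by
$$w=(\text{period},\ \text{integral of }u^c\text{ over a period})\in\mathbb R^N .$$
We normalize them by $\ell\cdot\phi^w(0)=\ell\cdot\bar u(0)$, and write $\bar u=\phi^{\bar w}$. With the phase $y$ as space variable, Whitham's system is
$$w_\tau+\mathcal F(w)_y=0,\qquad \mathcal F(w)=\big(-c(w),\ [q(\phi^w)-c(w)\phi^w]^c\big); \tag{1.2}$$
compare [JNRZ, Appendix B]. The last entry is independent of $x$.

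Fix $k\ge2r+6$. A *marking* of $u\in C^k(\mathbb R)$ is an increasing sequence $(x_n)_{n\in\mathbb Z}$ with $\ell\cdot u(x_n)=\ell\cdot\bar u(0)$, such that
$$w_n:=\Big(x_{n+1}-x_n,\ \int_{x_n}^{x_{n+1}}u^c\,dx\Big)\longrightarrow\bar w\qquad(n\to-\infty).$$
For marked functions define
$$\mathcal V(u)=\sum_n\Big(|w_{n+1}-w_n|+\|u(x_n+\cdot)-\phi^{w_n}\|_{C^k[-2,2]}\Big),$$
$$\operatorname{dist}(u,u')=\sum_n\Big(|w_n-w_n'|+\|u(x_n+\cdot)-u'(x'_n+\cdot)\|_{C^k[-2,2]}\Big).$$
Gluing successive periods of the waves $\phi^{w_n}$ gives a function with $\mathcal V\le C\sum|w_{n+1}-w_n|$. In particular, $w_{+\infty}$ may differ from $\bar w$.

**Theorem 1 (BV stability).** Assume (D), (H), (N). There are $\delta_0,C>0$ such that, if $\mathcal V(u_0)\le\delta_0$, the solution of (1.1) is global, its markers move continuously, and for all $t\ge1$
$$\mathcal V(u(t))\le C\,\mathcal V(u_0).$$
Any two such solutions satisfy $\operatorname{dist}(u(t),u'(t))\le C\operatorname{dist}(u_0,u_0')$ for $t\ge1$.

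**Theorem 2 (Whitham limit beyond shocks).** Assume also that each field of (1.2) is genuinely nonlinear or linearly degenerate near $\bar w$. Let $u^\varepsilon$ be solutions with $\mathcal V(u^\varepsilon_0)\le\delta_0$, where $\delta_0$ is small, and suppose that $w^\varepsilon_{\lfloor y/\varepsilon\rfloor}(0)\to w^0(y)$ in $L^1_{\rm loc}$. Let $w$ be the entropy solution of (1.2) with datum $w^0$. Then for all $\tau,A>0$,
$$\varepsilon\sum_{|\varepsilon n|\le A}\big\|u^\varepsilon\big(x^\varepsilon_n(\tau/\varepsilon)+\cdot\,,\tau/\varepsilon\big)-\phi^{w(\varepsilon n,\tau)}\big\|_{C^k[-2,2]}\longrightarrow0\qquad(\varepsilon\to0).$$

Taking $u^\varepsilon=u$, $\tau=1$ and $\varepsilon=1/t$ gives the following.

**Corollary (Riemann problem).** Under these assumptions, let $\mathcal V(u_0)\le\delta_0$, and let $w^{\rm R}(y/\tau)$ solve the Riemann problem for (1.2) with states $\bar w$ and $w_{+\infty}$. Then
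$$\frac1t\sum_{|n|\le At}\|u(x_n(t)+\cdot\,,t)-\phi^{w^{\rm R}(n/t)}\|_{C^k[-2,2]}\longrightarrow0\qquad(t\to\infty).$$

**Theorem 3 (general viscosity).** Near a constant state $\bar u$, consider either of the following smooth systems.

(a) $u_t+f(u)_x=\varepsilon(B(u)u_x)_x$, where $f'(\bar u)$ has distinct real eigenvalues and the Majda–Pego condition [MP] holds:
$$\operatorname{Re}\operatorname{spec}\big(-i\xi f'(\bar u)-\xi^2B(\bar u)\big)\le-c_0\xi^2\qquad(\xi\in\mathbb R).$$

(b) The Navier–Stokes system $v_t=z_x$, $\ z_t+p(v)_x=\varepsilon(\mu(v)z_x)_x$ for $u=(v,z)$, with $p'<0<\mu$.

Let $u^0$ have small total variation and $u^0(-\infty)=\bar u$. Let $u^\varepsilon(0)$ be its mollification at scale $\varepsilon$. Then $u^\varepsilon$ is global and, for $t\ge\varepsilon$,
$$\operatorname{TV}u^\varepsilon(t)\le C\operatorname{TV}u^0,\qquad \|u^\varepsilon(t)-u'^\varepsilon(t)\|_{L^1}\le C\|u^0-u'^0\|_{L^1},$$
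with $C$ independent of $t$ and $\varepsilon$. If each field is genuinely nonlinear or linearly degenerate, then $u^\varepsilon$ converges in $L^1_{\rm loc}$ to the entropy solution.

We do not treat waves violating (N), periodic waves of partially parabolic systems, or the heat-conducting Navier–Stokes equations.

### 1.3. The idea

For $u_t+f(u)_x=Bu_{xx}$ with constant $B$, the linearized operator is $\mathcal L=\partial_t+\partial_x\mathcal A$, where $\mathcal A=f'(u)-B\partial_x$. One has
$$[\mathcal L,\mathcal A]h=f''(u)(u_t,h)+f''(u)(u_x,\mathcal Ah).$$
The right side is a Jacobian that measures wave interaction. If it is integrable in space-time, then $\mathcal A$ and its spectral projections preserve approximate solutions. This separates the characteristic families by linear algebra, without centre manifolds.

For each family we then need the length and area estimates of [BB]. We prove them in §4 for nonlocal operators with no maximum principle. To make $\mathcal A$ bounded, and to remove the periodic oscillations, we first pass to a lattice equation and put it in normal form.

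## 2. A lattice theorem

Let $E$ be a real Banach space, $\pi:E\to\mathbb R^N$ a bounded surjection, and $\nabla U_n=U_{n+1}-U_n$. Consider shift-equivariant maps $\Phi_s$, $1\le s\le4$, on a small ball of $\ell^\infty(\mathbb Z;E)$. Call them *local* if their derivatives satisfy
$$|\partial_s^l\,\Phi_s^{(i)}(U)(h^1,\dots,h^i)_0|\le C\prod_{j=1}^i\sum_ne^{-|n|/2}|h^j_n|,\qquad 1\le i\le4,\quad 0\le l\le2 .$$

**(L1)** $\Phi_s$ is local, $\Phi_s(0)=0$, and $\pi(\Phi_sU-U)=\nabla J_s(U)$ with $J_s$ local.

Fix a probability density $\beta\in C_c^\infty(1,2)$ and put $\hat\beta(z)=\int\beta(s)e^{-sz}ds$. We study the delay equation
$$U(t)=\int\beta(s)\,\Phi_s(U(t-s))\,ds+F(t),\qquad U=F=0\ \text{ for }t<0. \tag{2.1}$$
Let $K$ be the linear part of the integral, and $\mathbb G=(1-K)^{-1}$. Split $E=E_0\oplus\ker\pi$ and put $Q=\nabla\oplus1$. By (L1), equation (2.1) reads
$$U=\mathbb G\big(Q\mathcal N(U)+F\big),\qquad \mathcal N(U)(t)=\int\beta(s)\mathcal N_s(U(t-s))\,ds, \tag{2.2}$$
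where $\mathcal N_s$ is local and $\mathcal N_s(0)=0$, $\mathcal N_s'(0)=0$. We identify convolutions with their symbols: $\partial_x=i\xi$, $\partial_t=\lambda$, $\nabla=e^{i\xi}-1$.

**(L2)** $1-K(\xi,\lambda)$ is invertible for $\xi\in[-\pi,\pi]$ and $\operatorname{Re}\lambda\ge0$, except at $(0,0)$. Near that point,
$$\mathbb G=\sum_{j=1}^N\frac{r_j(\xi)\,l_j(\xi)}{\lambda-\lambda_j(\xi)}+\text{analytic},\qquad \lambda_j=-ia_j\xi-b_j\xi^2+O(\xi^3).$$
Here $r_j,l_j,\lambda_j$ are real-analytic functions of $i\xi$, the functional $l_j(0)$ vanishes on $\ker\pi$, $b_j>0$, and the numbers $0,a_1,\dots,a_N$ are distinct.

Write $\|F\|_\#=\|F\|_{L^1(\mathbb Z\times\mathbb R)}+\|\partial_tF\|_{L^1(\mathbb Z\times\mathbb R)}$.

**Theorem 4.** Assume (L1) and (L2). If $F_n\to0$ as $n\to-\infty$ and $\|\nabla F\|_\#$ is small, then the solution of (2.1) is global. For such forcings,
$$\sup_t\|\nabla U(t)\|_{\ell^1}\le C\|\nabla F\|_\#,\qquad \sup_t\|U(t)-U'(t)\|_{\ell^1}\le C\|F-F'\|_\# .$$

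Sections 3–5 prove this theorem.

## 3. Linear normal form

Write $X=(x,t)$ and $|X|=|x|+|t|$. For an operator $\mathcal K$ on functions of $X$, let $\|\mathcal K\|$ be the infimum of $\int e^{\gamma|X|}d\varpi$ over positive measures $\varpi$ on $\{t\ge0\}$ with $|\mathcal Kh|\le\varpi*|h|$. Let $\|\mathcal K\|_\circ$ be the least $C$ for which $\varpi=Ce^{-\gamma|X|}1_{t\ge0}\,dX$ works. The first is a Banach algebra norm, and
$$\|\mathcal K_1\mathcal K\mathcal K_2\|_\circ\le\|\mathcal K_1\|\,\|\mathcal K\|_\circ\,\|\mathcal K_2\| .$$
Products such as $\partial_x\mathcal K$ always mean composition.

Let $\mathfrak C$ be the convolutions of finite norm, and $\mathfrak C_{\mathbb Z}$ those supported in $\mathbb Z\times[0,\infty)$. Lattice operators act on functions of $x\in\mathbb R$ coset by coset. The rate $\gamma>0$ is decreased finitely many times in this section and then fixed. Shifting contours gives the following criteria for symbols analytic in $\Omega=\{|\operatorname{Im}\xi|\le2\gamma,\ \operatorname{Re}\lambda\ge-2\gamma\}$.

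**(F)** A symbol that is $O(\langle\xi\rangle^{-2}\langle\lambda+ia\xi\rangle^{-2})$, for some real $a$, lies in $\mathfrak C$ and has finite $\circ$-norm. A $2\pi$-periodic symbol that is $O(\langle\lambda\rangle^{-2})$ lies in $\mathfrak C_{\mathbb Z}$.

By *curve $j$* we mean the germ at $(0,0)$ of $\lambda=\lambda_j(\xi)$.

**Lemma 5.** Let $q(\xi)$ be a Banach-valued analytic germ at $0$, and let $\eta>0$. For small $\gamma$ there is $\tilde q\in q(0)+\nabla\mathfrak C_{\mathbb Z}$ with $\tilde q=q$ on curve $j$ and $\|\tilde q-q(0)\|\le\eta$.

*Proof.* For large $\tau$ let $g_\tau(n)=(4\pi b_j\tau)^{-1/2}e^{-(n-a_j\tau)^2/(4b_j\tau)}$. Let $\zeta$ be convolution with $\nabla g_\tau$ followed by the delay $\tau$. Since $g_\tau$ is unimodal, $\|\zeta\|\le C\tau^{-1/2}$ once $\gamma$ is small.

By Poisson summation, $\zeta(\xi,\lambda_j(\xi))=i\xi(1+o(1))$ uniformly for complex $|\xi|\le\tau^{-2/5}$. By Rouché's theorem this function has an analytic inverse on the disc of radius $\frac12\tau^{-2/5}$. Hence $q=\sum_lq_l\zeta^l$ on the curve, with $|q_l|\le C(2\tau^{2/5})^l$. The same series defines $\tilde q$, and $\|\tilde q-q(0)\|\le C\tau^{-1/10}$. ∎

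The construction preserves reality, so all operators below are real.

**Model operators.** Put
$$D_j=\lambda+ia_j\sin\xi+2b_j(1-\cos\xi)(1+\tilde p_j),$$
$$d_j=\lambda+ia_j\xi+b_j\xi^2\mathsf m_j,\qquad \mathsf m_j=\frac{1+\tilde q_j/(1+\xi^2)}{1+\xi^2/\nu^2}.$$
The requirement that $D_j$ and $d_j$ vanish on curve $j$ determines germs $p_j,q_j$ that vanish at $0$. We extend them by Lemma 5 with $\eta=\frac14$. Symbols without an index denote the corresponding diagonal matrices.

We have $d=\partial_t+\partial_x\mathcal A^0$, where $\mathcal A^0_j=a_j-ib_j\xi\mathsf m_j$ and $\|\mathcal A^0_j-a_j\|\le C\nu$. Let $g_*$ be the least distance between two of $0,a_1,\dots,a_N$. We choose $\nu$ so that
$$\|\mathcal A^0-\operatorname{diag}(a_j)\|\le g_*/16 .$$

For real $\xi$ and $\operatorname{Re}\lambda\ge0$,
$$\operatorname{Re}D_j\ge\operatorname{Re}\lambda+c|\nabla|^2,\qquad \operatorname{Re}d_j\ge\operatorname{Re}\lambda+c\min(\xi^2,1).$$
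Both symbols equal $\lambda$ at $\xi=0$, so near the origin each is a unit times $\lambda-\lambda_j$. Elsewhere in $\Omega$ they are bounded away from zero, apart from the periodic copies of the origin in the case of $D_j$.

**Green operator.** By Lemma 5, extend $(\partial_\lambda D_j)r_j$ and $l_j$ from curve $j$. Take the extensions as the columns of $R$ and the rows of $P$. Then
$$\mathbb G=RD^{-1}P+Z_0,\qquad PQ=\nabla P',\qquad R,P,P',Z_0\in\mathfrak C_{\mathbb Z}. \tag{3.1}$$
Indeed, the poles cancel in $Z_0$. Since $K=O(\langle\lambda\rangle^{-2})$, we have $Z_0=1-R(\lambda+1)^{-1}P+O(\langle\lambda\rangle^{-2})$, and (F) applies. The second identity holds because $l_j(0)$ vanishes on $\ker\pi$.

**Division by $d$.** Put $d_j^\infty=\lambda+ia_j\xi+b_j\nu^2$ and $\Sigma_0=(1-d/d^\infty)^2$. Both $1/d^\infty$ and $d-d^\infty$ lie in $\mathfrak C$, and $d-d^\infty=O(\langle\xi\rangle^{-2})$. Hence
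$$|\Sigma_{0,j}|\le C\langle\xi\rangle^{-4}\langle\lambda+ia_j\xi\rangle^{-2},\qquad\|\Sigma_0\|_\circ<\infty,\qquad(1-\Sigma_0)/d\in\mathfrak C .$$
If $q\in\mathfrak C$ vanishes on curve $j$, then $q/d_j\in\mathfrak C$: write it as $q(1-\Sigma_{0,j})/d_j+\Sigma_{0,j}q/d_j$ and use (F). In particular,
$$M_0:=\frac{d-D}{i\xi\,d}\in\mathfrak C .$$

For small $\mu>0$ define
$$\Sigma_1=\frac{\mu}{\mu+D},\qquad M=\Sigma_1M_0,\qquad Z_1=\frac1{\mu+D}+\Sigma_1\frac{1-\Sigma_0}{d}.$$
These lie in $\mathfrak C$, as do $\partial_t\Sigma_1$, $\partial_tZ_1$ and $\partial_xM=\Sigma_1-\Sigma_1D/d$. Direct substitution gives
$$1=DZ_1+\Sigma_0\Sigma_1D/d+\partial_xM. \tag{3.2}$$

The lower bound on $\operatorname{Re}D_j$ gives $|\nabla\Sigma_1|\le C\sqrt\mu$. It gives the same bound for $\lambda\Sigma_1-\mu=-(\mu+D-\lambda)\Sigma_1$. These periodic symbols are $O(\langle\lambda\rangle^{-1})$, so (F) applies to their powers. Thus, for small $\gamma$, the operators $\nabla\Sigma_1$ and $\partial_t\Sigma_1$ have spectral radius $O(\sqrt\mu)$.

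**Sampling.** Let $\mathsf S$ denote either of
$$(\mathsf S_0h)_n=h(n),\qquad(\mathsf S_1h)_n=\int_n^{n+1}h\,dx .$$
Both commute with lattice operators. Choose a smooth $\vartheta$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $\int_0^1\vartheta=0$. Put $(\iota\psi)(x)=\psi_n+\vartheta(x-n)\nabla\psi_n$ on $[n,n+1]$.

Then $\mathsf S\iota=1$. Also $\partial_x\iota=\iota'\nabla$, where $(\iota'\psi)(x)=\vartheta'(x-n)\psi_n$. So $\mathsf S\partial_xM\iota=(\nabla\Sigma_1)(\mathsf SM_0\iota')$ is a product of commuting convolutions. We fix $\mu$ so small that
$$\sum_{l\ge0}\|(M\partial_t)^l\|\,\|(\mathcal A^0)^{-l}\|<\infty,\qquad 1-\mathsf S\partial_xM\iota\ \text{ is invertible in }\mathfrak C_{\mathbb Z}. \tag{3.3}$$

## 4. Scalar estimates without a maximum principle

Fix $T<\infty$. Functions are integrable on $\{t\le T\}$ and vanish for $t<0$; the norm $\|\cdot\|_1$ is taken on that set. Put
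$$[h]=\sup_{t\le T}\int_{t-1}^t\!\int|h|,\qquad \langle\!\langle W\rangle\!\rangle=\iint_{t_X,t_Y\le T}e^{-\gamma|X-Y|}|W(X,Y)|\,dX\,dY,$$
and $(v\otimes h)(X,Y)=v(X)\otimes h(Y)$. An operator $\mathcal K$ acting in either variable multiplies $\langle\!\langle\cdot\rangle\!\rangle$ by at most $\|\mathcal K\|$. No constant below depends on $T$.

**Proposition 6.** There is $\theta_0>0$ with the following property. Let $\mathcal A_j=\mathcal A_j^0+\mathcal E_j$ be scalar operators with
$$\|\mathcal E_j\|+\|\mathcal E_j\|_\circ+\|\partial_x\mathcal E_j\|_\circ\le\theta_0 .$$
Put $\mathcal L_j=\partial_t+\partial_x\mathcal A_j$ and $|h|_j=\|\mathcal L_jh\|_1+\|\mathcal L_j\mathcal A_jh\|_1$. Then:

(a) $[h]\le C|h|_j$;

(b) $\langle\!\langle v\otimes h\rangle\!\rangle\le C|v|_j|h|_l$ for $j\ne l$;

(c) $\langle\!\langle v\otimes h-h\otimes v\rangle\!\rangle\le C|v|_j|h|_j$.

### 4.1. The dissipation lemma

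Let $\omega_r$ be the probability density proportional to $e^{-r|X|}$, and write $\omega=\omega_6$. Put
$$G(x,t)=\beta(t)(4\pi t)^{-1/2}e^{-x^2/4t},\qquad C_0=\sup G/\omega_2 .$$
Since $\beta'^2\le C\beta$, we have $G+|\partial G|\le C\sqrt{G\omega}$, where $\partial=(\partial_x,\partial_t)$.

Let $\Gamma$ be a causal scalar integral operator with $|\Gamma(X,Y)-G(X-Y)|\le\epsilon\,\omega(X-Y)$. Its kernel may change sign. Let $\mathbf h=(h,p)$, where $h$ and $p$ take values in $\mathbb R$ or $\mathbb R^2$, and put $\rho=|\mathbf h|$. Assume that for $t\le T$
$$|\mathbf h-\Gamma\mathbf h|\le\mathsf f,\qquad|p+\partial_xG*h|\le\epsilon\,\omega*\rho+\mathsf f,\qquad|h_t+p_x|\le\mathsf f, \tag{4.1}$$
with $\mathsf f\in L^1$. Extend $\mathbf h$ and $\mathsf f$ by zero for $t>T$.

Set $\mathbf n=\mathbf h/\rho$ where $\rho>0$. Elsewhere let $\mathbf n$ be a fixed unit vector in one extra, orthogonal dimension. For a kernel $\mathsf k$ define
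$$\Delta_{\mathsf k}(X)=\int\mathsf k(X-Y)\,\rho(Y)\,|\mathbf n(X)-\mathbf n(Y)|^2\,dY .$$
Use $\mathbf n(X)\cdot\mathbf n(Y)=1-\frac12|\mathbf n(X)-\mathbf n(Y)|^2$ to compute $\mathbf n\cdot(\mathbf h-\Gamma\mathbf h)$, which vanishes for $t>T$. This gives, on the whole plane,
$$\big|\rho-\Gamma\rho+\tfrac12\Delta_G\big|\le\epsilon\Delta_\omega+\mathsf f. \tag{4.2}$$

Let $\varphi(t)>0$ be bounded, with $\varphi(t)\le e^{|t-s|}\varphi(s)$ for all $s,t$. Write $\langle g\rangle_\varphi=\int\varphi g\,dX$. Then $\langle\omega_r*g\rangle_\varphi\le C\langle g\rangle_\varphi$ for $g\ge0$ and $r\ge2$. Finally, put $\mathsf A\mathbf h=(G*h,0)$.

**Lemma 7.** For a sufficiently small fixed $\epsilon$, there is a function $\mathsf r\ge0$ such that
$$\int\omega_2(X-Y)\,|\mathbf h(Y)-\mathsf A\mathbf h(X)|\,dY\le\frac{\omega_2*\rho(X)}{2+2C_0}+\omega_2*\mathsf r(X), \tag{4.3}$$
$$\langle\mathsf r+\Delta_\omega\rangle_\varphi\le C_*\langle\Gamma\rho-\rho\rangle_\varphi+C\langle\mathsf f\rangle_\varphi . \tag{4.4}$$
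The constants $\epsilon,C_*,C$ depend only on $\beta$.

*Proof.* Drop the index $\varphi$. Put $\bar h=G*h$ and
$$S=\mathsf f+\epsilon\Delta_\omega+\sqrt{\Delta_G\Delta_\omega}.$$
By Cauchy–Schwarz, $\Delta_{G+|\partial G|}\le CS$. For $t>T$ we have $\Delta_{\mathsf k}=2\,\mathsf k*\rho$, so $(G+|\partial G|)*\rho\le CS$ there. Together with (4.1), this gives on the whole plane
$$|\mathbf h-G*\mathbf h|+|p+\bar h_x|\le2\epsilon\,\omega*\rho+CS,\qquad|\bar h_t|\le C\omega*(|p|+S)+CS. \tag{4.5}$$
In particular $\rho\le C\omega*\rho+CS$.

*Step 1: $p$ is mostly small compared with $\rho$.* This is a nonlocal version of the integration by parts in Bernis's inequalities [Be].

Let $\eta\in(0,1)$, and let $n_p$ be the $p$-component of $\mathbf n$. Put $s=(|n_p|-\eta)_+$ and $\psi=s^2n_p/|n_p|$. Then $p\cdot\psi\ge\eta\rho s^2$. With $\delta\mathbf n=|\mathbf n(X)-\mathbf n(Y)|$,
$$|\psi(X)-\psi(Y)|\le C\big(s(Y)\,\delta\mathbf n+\delta\mathbf n^2\big),\qquad s(X)^2\le2s(Y)^2+2\,\delta\mathbf n^2 .$$
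Since $\int G_x\,dx=0$,
$$|\langle\psi\cdot\bar h_x\rangle|=\Big|\iint\varphi(t_X)G_x(X-Y)\big(\psi(X)-\psi(Y)\big)\cdot h(Y)\Big|\le C\langle\rho s^2\rangle^{1/2}\langle S\rangle^{1/2}+C\langle S\rangle .$$
Testing the bound for $p+\bar h_x$ against $\varphi\psi$ therefore gives
$$\eta\langle\rho s^2\rangle\le C\langle\rho s^2\rangle^{1/2}\langle S\rangle^{1/2}+C\langle S\rangle+C\epsilon\langle\rho s^2\rangle .$$
For $\epsilon\ll\eta$, the function $S'=S+\rho s^2/\eta$ thus satisfies
$$\langle S'\rangle\le C_\eta\langle S\rangle,\qquad|p|\le2\eta\rho+S' .$$

*Step 2: proof of (4.3).* By Step 1 and (4.5),
$$|\mathbf h-(\bar h,0)|+|\partial\bar h|\le C\eta\,\omega*\rho+C(S'+\omega*S'),$$
with $C$ independent of $\eta$. The product exponential measure $\omega_2$ satisfies the $L^1$ Poincaré inequality, and $\omega_2*\omega\le C\omega_2$. So for each $X$ there is a constant vector $h_X$ with
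$$\int\omega_2(X-Y)|\mathbf h(Y)-(h_X,0)|\,dY\le C\eta\,\omega_2*\rho(X)+C\omega_2*S'(X).$$
Moreover, $|\bar h(X)-h_X|$ is at most $C_0$ times the left side. Fixing $\eta$ small gives (4.3) with $\mathsf r=CS'$.

*Step 3: comparison of $\Delta_\omega$ with $\Delta_G$.* Put $\bar\rho=\omega_2*\rho$ and $\bar{\mathsf r}=\omega_2*\mathsf r$. Each changes by at most a factor $e^{2|Z|}$ under a shift by $Z$. Call $X$ *good* if $\bar\rho(X)>4\bar{\mathsf r}(X)$. At good points, (4.3) gives $\bar\rho\le4|G*\mathbf h|$.

At such points put $\bar{\mathbf n}=G*\mathbf h/|G*\mathbf h|$. Expanding the squares shows that
$$\Delta_G(X)=|G*\mathbf h|\,|\mathbf n-\bar{\mathbf n}|^2(X)+\int G(X-Y)\rho(Y)|\mathbf n(Y)-\bar{\mathbf n}(X)|^2dY .$$
Differentiating $\bar{\mathbf n}$ gives
$$|G*\mathbf h|\,|\partial\bar{\mathbf n}|\le\int|\partial G|(X-Y)\,\rho(Y)|\mathbf n(Y)-\bar{\mathbf n}(X)|\,dY\le C\sqrt{\bar\rho\,\Delta_G}.$$
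Hence $\bar\rho\,(|\mathbf n-\bar{\mathbf n}|^2+|\partial\bar{\mathbf n}|^2)\le C\Delta_G$ at good points.

Let $Z=X-Y$. If the whole segment $[Y,X]$ is good, then
$$\bar\rho(Y)\,\delta\mathbf n^2\le Ce^{2|Z|}\Big(\Delta_G(X)+\Delta_G(Y)+|Z|^2\int_0^1\Delta_G(Y+\tau Z)\,d\tau\Big).$$
Otherwise $\bar\rho(Y)\le4e^{4|Z|}\bar{\mathsf r}(Y)$. Integrate against $\varphi(t_X)\omega(Z)$, using $\rho\le C\bar\rho+CS$. Moving $\varphi$ along the segment costs at most $e^{|Z|}$, so the rate $6$ suffices. We obtain $\langle\Delta_\omega\rangle\le C\langle S\rangle$.

For small $\epsilon$, Young's inequality now gives
$$\langle\mathsf r+\Delta_\omega\rangle\le C\langle\Delta_G+\mathsf f\rangle .$$
Inserting this in (4.2), with $\epsilon$ smaller if necessary, gives $\langle\Delta_G\rangle\le4\langle\Gamma\rho-\rho\rangle+C\langle\mathsf f\rangle$. This proves (4.4). ∎

### 4.2. Proof of Proposition 6

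**Reduction to (4.1).** Drop the index $j$, and set the output of $\mathcal E$ to zero for $t>T$. For small $\kappa>0$ define
$$G_\kappa=\Sigma_0\,\hat\beta(d/\kappa),\qquad\mathcal W=(1-G_\kappa)/d,\qquad\Gamma=1-\mathcal W\mathcal L=G_\kappa-\mathcal W\partial_x\mathcal E .$$
The operator $e^{-sd}$ is a shift times the exponential of an element of $\mathfrak C$. Hence $G_\kappa,\mathcal W\in\mathfrak C$. Also $\mathcal W(0,0)>0$.

Use the variables $x'=\sqrt{\kappa/b}\,(x-at)$ and $t'=\kappa t$, with dual variables $\xi',\lambda'$. Then $d/\kappa=\lambda'+\xi'^2\mathsf m$. So the symbol of $G_\kappa$ tends pointwise, as $\kappa\to0$, to $\hat\beta(\lambda'+\xi'^2)$, which is the symbol of $G$.

Put $\sigma=\min(|\xi'|^2,1/\kappa)$. For $|\operatorname{Im}\xi'|\le6$ and $|\operatorname{Re}\lambda'|\le6$ we have $\operatorname{Re}(\xi'^2\mathsf m)\ge c\sigma-C$ and $|\xi'^2\mathsf m|\le C\sigma$. Therefore
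$$|G_\kappa|\le C(1+\kappa|\xi'|^2)^{-2}e^{-c\sigma}\langle\sigma\rangle^2\langle\lambda'\rangle^{-2}\le C\langle\xi'\rangle^{-4}\langle\lambda'\rangle^{-2}.$$
By dominated convergence on the shifted contours, the kernels of $G_\kappa$ and $i\xi'\mathsf mG_\kappa$ differ from $G$ and $G_x$ by $o(1)\,\omega$.

Fix $\kappa$ small, also requiring $\gamma|X|\ge6|X'|$. Then fix $\theta_0$ so small that all terms containing $\mathcal E$ have kernels much smaller than $\epsilon\omega$. Put $p=(\mathcal A-a)h/\sqrt{b\kappa}$. In the new variables,
$$\mathbf h-\Gamma\mathbf h=\mathcal W\mathcal L\mathbf h,\qquad h_{t'}+p_{x'}=\kappa^{-1}\mathcal Lh,\qquad G_\kappa p=-i\xi'\mathsf mG_\kappa h+G_\kappa\mathcal Eh/\sqrt{b\kappa}.$$
These identities give (4.1), with $\|\mathsf f\|_1\le C|h|_j$.

Since $d=\lambda$ at $\xi=0$, we also have
$$\int\Gamma g\,dx'=\beta_1*\int g\,dx'. \tag{4.6}$$
Here $\beta_1$ is $\beta$ convolved with two exponential densities. It is a probability density on $t'\ge1$, and $\beta_1\le Ce^{-6t'}$.

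**Proof of (a).** Take $\varphi=1$. By (4.6), $\langle\Gamma\rho-\rho\rangle_1=0$. So (4.4) and (4.2) give
$$\|\Delta_\omega\|_{L^1(\mathbb R^2)}+\|\mathcal W\mathcal L\rho\|_{L^1(\mathbb R^2)}\le C|h|_j. \tag{4.7}$$
After the final time, $\Delta_G=2G*\rho$. Its integral there dominates the mass of $\rho$ in the last unit of time. The same argument applies with any earlier final time, so $[\rho]\le C|h|_j$.

**Proof of (b).** We use Glimm's interaction potential, in the original variables. Let $\rho_j$ and $\rho_l$ be the functions $\rho$ associated with $v$ and $h$. For small fixed $r\le\gamma$, the kernel $\mathsf k_j=\omega_r*\mathcal W_j/\mathcal W_j(0,0)$ lies between $\frac34\omega_r$ and $\frac54\omega_r$. Put
$$\alpha_j=\mathsf k_j*\rho_j,\qquad\sigma_j=\mathsf k_j*\mathcal A_j\rho_j .$$
We may assume $\|\mathcal A_j-a_j\|\le g_*/8$, so that $|\sigma_j-a_j\alpha_j|\le\frac14g_*\alpha_j$.

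By (4.7), $\partial_t\alpha_j+\partial_x\sigma_j$ has $L^1(\mathbb R^2)$ norm at most $C|v|_j$. The same bound follows for $\sup_t\int\alpha_j\,dx$. The corresponding statements hold for $l$.

Up to source terms, the time derivative of $\iint_{x<y}\alpha_j(x)\alpha_l(y)\,dx\,dy$ is $\int(\alpha_j\sigma_l-\sigma_j\alpha_l)\,dx$. This integrand has a fixed sign and modulus at least $\frac12g_*\alpha_j\alpha_l$. Integrating in time gives $\int\alpha_j\alpha_l\,dX\le C|v|_j|h|_l$. This implies (b), because $\omega_r*\omega_r\ge ce^{-\gamma|\cdot|}$.

**Proof of (c).** Work in the rescaled variables and put
$$\mathbf Z(X,Y)=\mathbf v(X)\otimes\mathbf h(Y)-\mathbf h(X)\otimes\mathbf v(Y).$$
Then $\mathbf Z(Y,X)=-\mathbf Z(X,Y)^{\mathsf T}$. For fixed $Y$, the function $\mathbf Z(\cdot,Y)$ satisfies (4.1) with
$$\mathsf f(X,Y)=\mathsf f_v(X)|\mathbf h(Y)|+\mathsf f_h(X)|\mathbf v(Y)| .$$

Let $\mathsf b(t)=1_{t\ge0}\int_t^\infty\beta_1$ and $\varphi_0=\mathsf b*e^{-|\cdot|}$. This weight is admissible and comparable to $e^{-|t|}$. Apply (4.4) with $\varphi(t)=\varphi_0(t-t_Y)$, and integrate in $Y$.

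We have $\beta_1-\delta=-\mathsf b'$, where $\delta$ is the Dirac mass. So by (4.6), the first term on the right of (4.4) contributes
$$C_*\iint\big(\mathsf b(-\,\cdot)*\mathsf b*e^{-|\cdot|}\big)'(t_X-t_Y)\,|\mathbf Z(X,Y)|\,dX\,dY .$$
This vanishes, because the weight is odd and $|\mathbf Z|$ is symmetric. Using the bound on $[\rho]$ for the other term, we get
$$\iint e^{-|t_X-t_Y|}\,\mathsf r(X,Y)\,dX\,dY\le C|v|_j|h|_j. \tag{4.8}$$

Now fix $X_0$, and let $\|\cdot\|_{X_0}$ be the $L^1$ norm with weight $\omega_2(X_0-X)\omega_2(X_0-Y)$. Let $\mathsf A_1$ apply $\mathsf A$ in the first variable and evaluate at $X_0$; define $\mathsf A_2$ likewise. Their norms are at most $C_0$. Antisymmetry gives $\mathsf A_1\mathsf A_2\mathbf Z=0$, so
$$\mathbf Z=(1-\mathsf A_1)\mathbf Z+\mathsf A_1(1-\mathsf A_2)\mathbf Z .$$
By (4.3) and symmetry,
$$\|\mathbf Z\|_{X_0}\le\tfrac12\|\mathbf Z\|_{X_0}+(1+C_0)\|\mathsf r\|_{X_0}.$$
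Integrate in $X_0$ and use (4.8), together with $ce^{-2|X|}\le\omega_2*\omega_2\le Ce^{-|t|}$. This proves (c). ∎

## 5. Proof of Theorem 4

We construct a function $U(x,t)$, defined for all real $x$, whose restriction to $\mathbb Z$ solves (2.2). It need not solve the equation on the other cosets. Let $\theta$ be a small constant; the constants $C$ below do not depend on it.

### 5.1. The flux operator

Suppose that $U$ is given for $t\le T-1$, with $|U|\le\theta$. Because of the delay, $\mathbf a=\mathcal N'(U)$ is defined for $t\le T$. Locality gives $\|\mathbf a\|+\|\partial_t\mathbf a\|\le C\theta$; for the second term, the derivative falls on $\beta(s)\mathcal N_s'$.

Write $\nabla=\partial_x\mathsf B$, where $\mathsf B$ is the average over a unit interval. Define $\mathcal H,\mathcal Y,\mathcal A$ by
$$\begin{aligned}
\mathcal H&=R(\Sigma_0+Z_1\nabla\mathcal Y)+Z_0Q\,\mathbf a\mathcal H,\\
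\mathcal Y+M\partial_t\,\mathcal Y\mathcal A^{-1}&=P'\mathbf a\mathcal H,\\
\mathcal A&=\mathcal A^0-\Sigma_1\mathsf B\mathcal Y .
\end{aligned}\tag{5.1}$$

By (3.3), the map $\mathcal Y\mapsto\mathcal Y+M\partial_t\mathcal Y(\mathcal A^0)^{-1}$ is inverted by a Neumann series. Expand $\mathcal A^{-1}$ about $(\mathcal A^0)^{-1}$ and substitute repeatedly. This expresses $\mathcal Y$ and $\mathcal H-R\Sigma_0$ as sums of words
$$C_0\,\mathbf a\,C_1\,\mathbf a\cdots C_{l-1}\,\mathbf a\,R\Sigma_0C_l,\qquad C_i\in\mathfrak C,\quad l\ge1. \tag{5.2}$$
The series is majorized by the solution of
$$y=C\Big(\alpha h+\frac{y^2}{1-Cy}\Big),\qquad h=C(1+y+\alpha h),$$
which is analytic at $\alpha=0$. So the products $\prod\|C_i\|$, summed over the words of length $l$, are at most $C^l$. Thus (5.1) has a causal solution with
$$\|\mathcal Y\|+\|\mathcal Y\|_\circ\le C\theta,\qquad\|\mathcal H\|+\|\mathcal H\|_\circ\le C .$$

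Put
$$\mathcal L=\partial_t+\partial_x\mathcal A=d-\Sigma_1\nabla\mathcal Y,\qquad\|h\|_*=\|\mathcal Lh\|_1 .$$
The operator $\mathcal L$ is a diagonal transport operator plus a bounded causal one. So $\mathcal L^{-1}$ is bounded on $L^1$ over each finite time interval.

Call $U$ *admissible up to $T$* if, on $t\le T$, it is in $W^{1,1}_{\rm loc}$, continuous in $x$, bounded by $\theta$, and
$$\langle\!\langle U_t\otimes h+U_x\otimes\mathcal Ah\rangle\!\rangle\le\theta\|h\|_*\quad\text{for all }h. \tag{5.3}$$

**Proposition 8.** If $U$ is admissible up to $T-1$, then on $t\le T$:
$$\|\partial_t\mathcal Kh+\partial_x\mathcal K\mathcal Ah-\mathcal K\mathcal Lh\|_1\le C\theta\|h\|_*\quad\text{for }\mathcal K=\mathcal A,\mathcal Y,\mathcal H; \tag{5.4}$$
$$\|\mathcal Ah\|_*+\|\mathcal A^{-1}h\|_*+[h]\le C\|h\|_*; \tag{5.5}$$
$$\langle\!\langle v\otimes\mathcal Ah-\mathcal Av\otimes h\rangle\!\rangle\le C\|v\|_*\|h\|_* . \tag{5.6}$$

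*Proof.* Apply a word (5.2) to the pair $(h,\mathcal Ah)$, whose space-time divergence is $\mathcal Lh$. Convolutions commute with the divergence. Consider a letter $\mathbf a$, and let $\mathcal K'$ be the part of the word to its right. By Leibniz's rule, this letter creates the error
$$\mathcal N''(U)(U_t,\mathcal K'h)+\mathcal N''(U)(U_x,\mathcal K'\mathcal Ah).$$
The rule applies because $\mathcal K'$ contains $\Sigma_0$, so $\mathcal K'h$ and $\mathcal K'\mathcal Ah$ are bounded.

By locality and the delay, the $L^1$ norm of this error is at most $C\|\mathcal K'\|_\circ$ times the left side of (5.3) at time $T-1$. Summing over letters and words proves (5.4).

For $\mathcal K=\mathcal A$, (5.4) says that $\mathcal L\mathcal A\mathcal L^{-1}=\mathcal A+O(\theta)$ on $L^1$. Hence $\mathcal A^{\pm1}$ are bounded for $\|\cdot\|_*$. So are the Riesz projections
$$\Pi_j=\frac1{2\pi i}\oint_{|z-a_j|=g_*/2}(z-\mathcal A)^{-1}dz,\qquad\sum_j\Pi_j=1 .$$
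Since $\mathcal A^0$ is diagonal, $\|\Pi_j-e_je_j^{\mathsf T}\|\le C\theta$.

Put $I_j=\Pi_je_j(e_j^{\mathsf T}\Pi_je_j)^{-1}$. Then $e_j^{\mathsf T}I_j=1$, and $e_j^{\mathsf T}$ is injective on the range of $\Pi_j$. With $h^j=e_j^{\mathsf T}\Pi_jh$ and $\mathcal A_j=e_j^{\mathsf T}\mathcal AI_j$, it follows that
$$h=\sum_jI_jh^j,\qquad(\mathcal Ah)^j=\mathcal A_jh^j,\qquad\mathcal L_jh^j=e_j^{\mathsf T}\mathcal L\Pi_jh .$$
In particular $|h^j|_j\le C\|h\|_*$. Also $\mathcal A_j-\mathcal A_j^0=-e_j^{\mathsf T}\Sigma_1\mathsf B\mathcal YI_j$ satisfies the hypothesis of Proposition 6. Part (a) of that proposition completes (5.5).

For (5.6), expand
$$v\otimes\mathcal Ah-\mathcal Av\otimes h=\sum_{j,l}(I_j\otimes I_l)\big(v^j\otimes\mathcal A_lh^l-\mathcal A_jv^j\otimes h^l\big).$$
The terms with $j\ne l$ are bounded by part (b). For $j=l$ the bracket equals
$$(1\otimes\mathcal A_j)(v^j\otimes h^j-h^j\otimes v^j)+(h^j\otimes\mathcal A_jv^j-\mathcal A_jv^j\otimes h^j),$$
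and part (c) applies to both terms. ∎

### 5.2. The sampled linear problem

**Proposition 9.** Let $U$ be admissible up to $T-1$, and let $\mathsf S$ be $\mathsf S_0$ or $\mathsf S_1$. On $t\le T$, the equation
$$\mathsf SV=\mathbb G\,(Q\,\mathsf S\mathbf aV+\mathsf g) \tag{5.7}$$
has a causally constructed solution $V=\mathcal Hh+\iota e$ with
$$\|h\|_*+\|e\|_\#\le C\|\mathsf g\|_\# .$$
Consequently $\sup_t\big(\|V(t)\|_{L^1}+\|\mathsf SV(t)\|_{\ell^1}\big)\le C\|\mathsf g\|_\#$.

*Proof.* Put $\mathsf E h=\partial_t\mathcal Y\mathcal A^{-1}h+\partial_x\mathcal Yh$. Applying (5.4) to $\mathcal A^{-1}h$ and using (5.5) gives $\|\mathsf Eh\|_1\le C\theta\|h\|_*$.

By (3.1), (5.1) and then (3.2),
$$\begin{aligned}
\mathcal Hh-\mathbb GQ\mathbf a\mathcal Hh&=RD^{-1}\big[D\Sigma_0h+(DZ_1-1)\nabla\mathcal Yh-\nabla M\partial_t\mathcal Y\mathcal A^{-1}h\big]\\
&=RD^{-1}\big[\Sigma_0(D/d)\mathcal Lh-\nabla M\,\mathsf Eh\big].
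\end{aligned}$$
Take $h=\mathcal L^{-1}\Sigma_1\iota\psi$, where $\psi$ is a lattice function. Using (3.2) once more, we find
$$\mathsf S(\mathcal Hh-\mathbb GQ\mathbf a\mathcal Hh)=RD^{-1}\big[(1-\mathsf S\partial_xM\iota)\psi-\mathsf S\nabla M\,\mathsf Eh\big]-R\,\mathsf SZ_1\iota\psi .$$
Point sampling is legitimate: $\mathcal Hh$ is continuous in $x$, and $M$ maps $L^1$ into $L^1_tW^{1,1}_x$.

Put $\mathsf g'=\mathsf g+Q\,\mathsf S\mathbf a\iota e$. By (3.1), equation (5.7) holds provided
$$(1-\mathsf S\partial_xM\iota)\psi=P\mathsf g'+\mathsf S\nabla M\,\mathsf Eh,\qquad e=R\,\mathsf SZ_1\iota\psi+Z_0\mathsf g' .$$
The terms containing $\mathsf E$ or $\mathbf a$ have norm $O(\theta)$ as operators on $(\psi,e)\in L^1$. So (3.3) and a Neumann series solve this system in $L^1$.

The bound on $\partial_te$ follows because $\partial_tZ_1$ and $\partial_t\mathbf a$ are bounded. The last assertion follows from (5.5) and $\|\mathcal H\|_\circ\le C$. ∎

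### 5.3. Closing the argument

Let $\delta=\|\nabla F\|_\#$. Start from $U=0$ on $t\le0$, and proceed by unit time steps.

Suppose that $U$ has been constructed and is admissible up to $T-1$. Apply Proposition 9 with $\mathsf S=\mathsf S_1$ and $\mathsf g=\nabla F$, obtaining $V=\mathcal Hv+\iota e$. Define
$$U(x,t)=\int_{-\infty}^xV(y,t)\,dy,\qquad t\le T .$$
By causality this extends the previous $U$. It satisfies $\sup_t\|U_x(t)\|_{L^1}\le C\delta$.

By (5.4), $\|V_t+\partial_x\mathcal H\mathcal Av\|_1\le C\delta$. Integrating in $x$ gives
$$U_t=-\mathcal H\mathcal Av+e',\qquad\|e'\|_{L^1_tL^\infty_x}\le C\delta .$$
Therefore
$$U_t\otimes h+U_x\otimes\mathcal Ah=(\mathcal H\otimes1)(v\otimes\mathcal Ah-\mathcal Av\otimes h)+e'\otimes h+\iota e\otimes\mathcal Ah .$$
By (5.6) and (5.5), the right side has $\langle\!\langle\cdot\rangle\!\rangle$-norm at most $C\delta\|h\|_*$. If $C\delta\le\theta$, then $U$ is admissible up to $T$. The induction therefore continues for all time.

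On $\mathbb Z$ we have $\mathsf S_1V=\nabla U$ and $\mathsf S_1\mathbf aV=\nabla\mathcal N(U)$. So (5.7) is $\nabla$ applied to (2.2). Both sides of (2.2) vanish at $n=-\infty$, so $U|_{\mathbb Z}$ is the solution. This proves the first estimate of Theorem 4.

For the second, join $F$ to $F'$ by a segment. The derivative of the solution along the segment solves $\dot U=\mathbb G(Q\mathbf a\dot U+F'-F)$ on $\mathbb Z$. Since $\mathsf S_0\mathbf a=\mathbf a\,\mathsf S_0$, Proposition 9 with $\mathsf S=\mathsf S_0$ gives $\|\dot U(t)\|_{\ell^1}\le C\|F'-F\|_\#$. Integrating along the segment completes the proof. ∎

## 6. From the PDE to the lattice

We use the classical theory of uniformly parabolic systems [E, So]. In $C_b^{2r+\alpha}$, $0<\alpha<1$, equation (1.1) is well posed for a time depending on the norm of the datum. The solution depends smoothly on the datum and is smooth for $t>0$. The linearized equations obey Schauder estimates. These persist with the weights $(\cosh x)^{-i}$, since conjugation adds only bounded lower-order terms.

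### 6.1. The maps $\Phi_s$

Choose $0\le\chi\in C_c^\infty(-\frac34,\frac34)$ with $\sum_n\chi(\cdot-n)=1$. Let $E$ consist of the pairs $(p,v)$ with $p\in\mathbb R$ and $v\in C^k$ supported in $[-1,1]$. Put $\pi(p,v)=(p,\int v^c)$.

A small sequence $U_n=(p_n,v_n)$ determines a function, up to translation, by the *reconstruction*
$$x_{n+1}-x_n=1+p_n,\qquad u=\sum_n(\chi\bar u+v_n)(\cdot-x_n).$$
Conversely, a marked function has the *chart*
$$p_n=x_{n+1}-x_n-1,\qquad v_n(y)=\frac{\chi(y)\,u(x_n+y)}{\sum_l\chi(y+x_n-x_l)}-\chi(y)\bar u(y).$$
Reconstruction applied to the chart returns $u$.

Define $\Phi_s$ as follows: reconstruct, solve (1.1) for time $s$, locate the markers near the old points $x_n$, and take the chart.

The weighted estimate for differences keeps the solution within $C\|U\|_\infty$ of $\bar u(\cdot-x_n)$ near each $x_n$. So for small $U$ it exists up to time $4$, and the implicit function theorem gives its markers. Clearly $\Phi_{s+s'}=\Phi_s\Phi_{s'}$.

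*Locality.* Normalize $x_0=0$. Varying $U_n$ changes the reconstruction only where $|x|\ge|n|/2-2$. So for $i\le4$, its $i$-th variation has $C^{2r+\alpha}$ norm near $x$ at most
$$Ce^{i|x|}\prod_j\sum_ne^{-|n|/2}|h_n^j| .$$
The $i$-th variation of the solution solves a linear parabolic system whose source consists of products of lower variations. Weighted Schauder estimates propagate the bound. Parabolic smoothing then gives the bounds in $C^k$, and for the $s$-derivatives, when $s\ge1$.

*Conservation.* The first component of $J_s(U)_n$ is $x_n(s)-x_n(0)$. The others are the gain in mass of the pieces with label below $n$:
$$\Big[\int\Big(\sum_{l<n}(\chi\bar u+v_l)(x-x_l)-1_{x<y}\,u\Big)^c dx\Big]_{t=0}^{t=s}-\int_0^sq(u)^c(y,t)\,dt .$$
The first integrand has compact support, and the expression is independent of $y$. Taking $y=x_n(0)$ shows that it is local. Taking differences in $n$ gives (L1).

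### 6.2. The spectrum

Let $K_s(\xi)$ be the symbol of $\Phi_s'(0)$. These operators are compact and analytic in $\xi$, and they commute for fixed $\xi$.

For real $\xi\notin2\pi\mathbb Z$, a variation $e^{i\xi n}(p,v)$ moves the markers by $e^{i\xi n}p/(e^{i\xi}-1)$. So the linearized reconstruction $\mathsf R_\xi$ produces a Bloch function. If $\mathsf C_\xi$ is the linearized chart, then
$$K_s(\xi)=\mathsf C_\xi\,e^{sL_\xi}\,\mathsf R_\xi,\qquad\mathsf R_\xi\mathsf C_\xi=1 .$$
Thus the nonzero eigenvalues of $K_s(\xi)$ and $K(\xi,\lambda)$ are given by $e^{sz}$ and $\hat\beta(\lambda-z)$, for $z\in\operatorname{spec}L_\xi$, with multiplicity. By continuity this remains true at $\xi=0$. Since $|\hat\beta|<1$ on the closed right half-plane minus the origin, (D) gives the invertibility required in (L2).

The eigenvalue $1$ of $K_1(0)$ has multiplicity $N$, and $\pi K_1(0)=\pi$. So it is semisimple, its left eigenvectors vanish on $\ker\pi$, and
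$$K_1(0)|_{\ker\pi}\ \text{ has spectral radius less than }1. \tag{6.1}$$

On the critical subspace, $(K_1(\xi)-1)/\xi$ is analytic, with distinct eigenvalues $-ia_j$ at $\xi=0$. Hence the $\lambda_j$ and their rank-one projections $\mathsf P_j(\xi)$ are analytic, and
$$\mathbb G=\sum_j\frac{\mathsf P_j(\xi)}{1-\hat\beta(\lambda-\lambda_j(\xi))}+\text{analytic}.$$
Reality and (D) show that $a_j,b_j$ are real and $b_j\ge c_0$. Together with (N), this proves (L2).

### 6.3. The wave family

By (6.1) and the implicit function theorem, the constant fixed points of $\Phi_1$ form a family $\mathcal U(w)$ with $\pi\mathcal U(w)=w-\bar w$. By commutation and uniqueness, every $\Phi_s$ fixes them. So they are the charts of the travelling waves $\phi^w$, and $J_s(\mathcal U(w))=-s\mathcal F(w)$. They depend smoothly on $w$, since $k$ can be taken arbitrarily large.

Linearize (L1), apply it to the $j$-th eigenvector, and expand to first order in $\xi$. This gives
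$$\mathcal F'(\bar w)\,\pi r_j(0)=a_j\,\pi r_j(0).$$
So (1.2) is strictly hyperbolic near $\bar w$.

### 6.4. Proof of Theorem 1

Let $U(t)=\Phi_t(U(0))$ for $1\le t\le4$. Take a smooth $\chi_0(t)$ equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Put
$$F(t)=\chi_0(t)U(t)-\int\beta(s)\,\Phi_s\big((\chi_0U)(t-s)\big)\,ds\quad(t\le4),\qquad F(t)=0\quad(t>4). \tag{6.2}$$
The semigroup property makes $F$ continuous at $t=4$. It also shows that the solution of (2.1) continues the PDE solution.

By locality, $\|F-F'\|_\#\le C\|U(0)-U'(0)\|_{\ell^1}$. Applying this to a shift gives $\|\nabla F\|_\#\le C\|\nabla U(0)\|_{\ell^1}$. Theorem 4 therefore gives global existence and, for $t\ge1$,
$$\|\nabla U(t)\|_{\ell^1}\le C\|\nabla U(0)\|_{\ell^1},\qquad\|U(t)-U'(t)\|_{\ell^1}\le C\|U(0)-U'(0)\|_{\ell^1}. \tag{6.3}$$

Let $\zeta_n=U_n-\mathcal U(\bar w+\pi U_n)\in\ker\pi$. In computing $\Phi_s(U)_n$, replace $U$ by the constant sequence equal to $U_n$. The resulting errors have sum at most $C\|\nabla U\|_{\ell^1}$. By (6.1), in an equivalent norm,
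$$\|\zeta(t+1)\|_{\ell^1}\le c_1\|\zeta(t)\|_{\ell^1}+C\|\nabla U(t)\|_{\ell^1},\qquad c_1<1 .$$
Hence, for $t\ge1$,
$$\|\nabla U(t)\|_{\ell^1}+\|\zeta(t)\|_{\ell^1}\le C\big(\|\nabla U(0)\|_{\ell^1}+\|\zeta(0)\|_{\ell^1}\big). \tag{6.4}$$

The chart and the reconstruction involve only neighbouring cells, and they exchange $\phi^w$ and $\mathcal U(w)$. So $\mathcal V(u)$ is comparable to $\|\nabla U\|_{\ell^1}+\|\zeta\|_{\ell^1}$. Likewise $\|U-U'\|_{\ell^1}\le C\operatorname{dist}(u,u')$. The converse inequality holds for $t\ge1$, when the solutions are bounded in $C^{k+1}$. This proves Theorem 1. ∎

### 6.5. The estimates of Theorem 3

Scale $\varepsilon$ to $1$. Keep $x_n=n$ fixed and omit the component $p$ from $E$. The equilibria $\mathcal U(w)$ are now the constant states.

In case (a), a Galilean change of frame ensures (N). Sections 6.1–6.4 then apply with $N=m$.

In case (b), use $C^{1+\alpha}\times C^{2+\alpha}$ in place of $C^k$. Substituting $v=v_0+\int_0^tz_x$ gives a scalar uniformly parabolic equation for $z$, with Volterra terms. Schauder estimates and the implicit function theorem in $C^{2+\alpha,1+\alpha/2}$ give a smooth solution map near $\bar u$. Rescaling time makes $s$ a parameter in this argument, which gives smoothness in $s$. The weighted estimates give (L1) as before.

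The linearized flow in case (b) is a Fourier multiplier whose exponents at frequency $\eta$ solve
$$\lambda^2+\mu\eta^2\lambda-p'\eta^2=0 .$$
For $\eta$ away from $0$, their real parts are uniformly negative. Near $0$ they equal $\pm i\sqrt{-p'}\,\eta-\frac12\mu\eta^2+O(\eta^3)$.

For $s\ge1$, this multiplier is a symbol of order zero in the variables $(v,\langle\eta\rangle z)$. The same holds for the inverses needed in (L2) and (6.1), away from $\eta=0$. Such symbols are bounded on Hölder spaces. So (L2) and (6.1) hold, and therefore so do (6.3) and (6.4).

In both cases, for mollified data the right sides of (6.3) and (6.4) are bounded by $C\operatorname{TV}u^0$ or $C\|u^0-u'^0\|_{L^1}$, as appropriate. The left sides control the total variation and the $L^1$ distance. Undoing the scaling gives the stated estimates. The convergence statement is proved next.

## 7. The hyperbolic limit

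We prove Theorem 2 and the convergence in Theorem 3 together. Put
$$w^\varepsilon(y,\tau)=\bar w+\pi U^\varepsilon_{\lfloor y/\varepsilon\rfloor}(\lfloor\tau/\varepsilon\rfloor).$$

**Compactness.** By (6.4) and locality, the sequences $\Phi_sU-U$ and $J_1(U)+\mathcal F(\bar w+\pi U)$ have $\ell^1$ norm at most $C\delta_0$. So $w^\varepsilon$ has total variation at most $C\delta_0$, and it is Lipschitz in time in $L^1$ up to an error $O(\varepsilon)$.

By Helly's theorem, a subsequence converges in $L^1_{\rm loc}$ at every time. By (L1), the limit $w$ is a weak solution of (1.2) with datum $w^0$. In view of (6.4), it remains only to identify $w$.

Iterating the locality estimate gives, at integer times,
$$|U_n(t)-U_n'(t)|\le e^{Ct}\sum_le^{-|l|/4}|U_{n+l}(0)-U'_{n+l}(0)| .$$
So the limits have a finite propagation speed $\Lambda$.

**Smooth solutions are limits.** Let $\tilde w$ be a smooth solution of (1.2) on $[0,\tau_1]$, of small variation, with $\tilde w-\bar w$ compactly supported. Insert
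$$U^{\rm app}_n(t)=\big(\mathcal U(\tilde w)+\varepsilon U^1\big)(\varepsilon n,\varepsilon t)$$
in (2.1), and expand in $\varepsilon$.

The term of order $0$ vanishes. By (L1), the $\pi$-component of the term of order $1$ is a multiple of $\tilde w_\tau+\mathcal F(\tilde w)_y=0$. The rest of that term is cancelled by a unique $U^1\in\ker\pi$, because $1-\int\beta(s)\Phi_s'(\mathcal U(\tilde w))\,ds$ is invertible on constant sequences in $\ker\pi$.

The residual is then $O(\varepsilon^2)$, and its differences and time derivative are $O(\varepsilon^3)$. All of them decay exponentially away from the support. Cut off the residual after time $\tau_1/\varepsilon$.

The forcing for $\chi_0U^{\rm app}$ now differs from the forcing (6.2) of the exact solution with datum $U^{\rm app}(0)$ by a term $F^1$ with
$$\|F^1\|_\#=O(1),\qquad\|\nabla F^1\|_\#=O(\varepsilon).$$
By Theorem 4, the two functions stay within $O(1)$ in $\ell^1$. So the rescaled exact solutions converge to $\tilde w$.

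**A local stability inequality.** Let $I$ be a bounded interval, and let $I'$ be its enlargement by $\Lambda(\tau_1-\tau_0)$ on each side. At time $\tau_0/\varepsilon$, form the lattice datum equal to $U^\varepsilon$ over $I'$ and to $U^{\rm app}$ elsewhere. Its variation is small. Finite propagation and (6.3) give
$$\int_I|w-\tilde w|(\tau_1)\,dy\le C\int_{I'}|w-\tilde w|(\tau_0)\,dy \tag{7.1}$$
for every smooth solution $\tilde w$ as above on $[\tau_0,\tau_1]$. The constant does not depend on $\tilde w$. The inequality is scale invariant, so it also holds for blow-ups of $w$.

**Admissibility of jumps.** At a point of approximate jump, the blow-up of $w$ is a single discontinuity $(w^-,w^+)$ satisfying the Rankine–Hugoniot conditions. Let $\alpha=|w^+-w^-|$, so that $0<\alpha\le C\delta_0$.

In a linearly degenerate family, the jump is an admissible contact. In a genuinely nonlinear family, it is either a Lax shock or an expansion shock. Suppose that it is an expansion shock.

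The Hugoniot and rarefaction curves have second-order contact. So a rarefaction joins $w^-$ to a state within $C\alpha^3$ of $w^+$. Let $\tilde w$ be the corresponding smooth simple wave, with initial width $\eta$. Far outside the region considered, let it return slowly to $\bar w$.

Apply (7.1) over unit time, on a fixed interval containing the fan, and let $\eta\to0$. The fan has width and height comparable to $\alpha$, so the left side is at least $c\alpha^2$. The right side is at most $C\alpha^3$. This is impossible when $\delta_0$ is small. Hence every jump of $w$ satisfies the Liu condition.

**Uniqueness.** Bressan and De Lellis [BDL, Theorem 1.1] prove the following for strictly hyperbolic systems. Every $L^1$-continuous weak solution that takes values in the domain of the semigroup of [BB], and whose approximate jumps satisfy the Liu condition, is a trajectory of that semigroup. The domain contains all $L^1$ perturbations of $\bar w$ of sufficiently small total variation.

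Their theorem applies after we set $U_n^\varepsilon(0)=0$ for $|\varepsilon n|$ larger than a fixed constant. Finite propagation removes this truncation. Thus every subsequential limit is the entropy solution, and the whole family converges. This completes the proofs of Theorems 2 and 3. ∎
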